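\documentclass[12pt]{article}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}

\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\VV}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\inv}{^{-1}}
\newcommand{\St}[1]{G_{\{#1\}}}
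\newcommand{\defin}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator*{\avg}{avg}

\title{Unitary representations of the $C^1$ diffeomorphism groups of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all continuous unitary representations of $\Diff^1_0(M)$, for every closed connected manifold $M$. They are the direct sums of representations induced from stabilizers of finite sets through finite-dimensional Lie quotients. It follows that $\Diff^1_0(M)$ has property (T) and that $\Diff^1_+(S^1)$ is of type I. The same list is incomplete in every regularity $r>1$. For $r<1+\frac12\dim M$, we show that every representation is carried by closed sets of dimension at most $2(r-1)$, and we deduce restrictions on quasi-invariant measures. The starting point is the notion of dissociation, which Barritault, Jahel and Joseph used for isometry groups of Urysohn spaces.
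\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $d\geq1$, and let $D$ be the group of smooth diffeomorphisms of $M$ that are isotopic to the identity. For a real number $r\geq1$, we write $G^r$ for the closure of $D$ among the $C^r$ diffeomorphisms, using H\"older norms when $r$ is not an integer. These are Polish groups, and $G=G^1$ is the identity component $\Diff^1_0(M)$.

The problem of describing the unitary representations of diffeomorphism groups dates from the 1970s. Kirillov \cite{Kirillov} and Vershik, Gelfand and Graev \cite{VGG} built representations on sections of bundles over configuration spaces. Goldin, Menikoff and Sharp \cite{GMS} found the twisted versions now associated with braid groups. Other families come from measures on infinite closed sets \cite{Is1,Is2} or on groups of less regular diffeomorphisms \cite{Shavgulidze}; see also \cite{Neretin}. These works construct representations, or describe those that satisfy an additional hypothesis. To our knowledge, no complete classification was known for any $M$ and any $r\geq1$.

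We solve the problem for $r=1$. Given a closed set $A\subseteq M$, let $\St A$ be its setwise stabilizer in $G$. Let $G_A$ be the closure of the group of endpoints of smooth isotopies that start at the identity and are supported away from $A$. If $A$ is finite, then
\[L_A=\St A/G_A\]
is a Lie group locally isomorphic to $\GL_d(\R)^{|A|}$, whose group of components is a quotient of a braid group of $M$ (Lemma \ref{lem.stabilizers}). For each $n\geq0$, fix a set $A_n\subseteq M$ with $n$ points.

\begin{theorem}[see Theorem \ref{thm.classification}]\label{intro.main}
Every continuous unitary representation of $G=\Diff^1_0(M)$ is isomorphic to
\[\bigoplus_{n\geq0}\Ind_{\St{A_n}}^G(\sigma_n),\]
where $\sigma_n$ is a possibly zero unitary representation of $L_{A_n}$, unique up to isomorphism. Induction identifies the unitary dual of $G$, as a set, with the disjoint union of the unitary duals of the Lie groups $L_{A_n}$.
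\end{theorem}

The representations in this list are of the kind constructed in \cite{Kirillov,VGG,GMS}. What is new is that there are no others. This fails for $G^r$ as soon as $r>1$ (Remark \ref{rem.sharp}), and we do not classify the representations of those groups. For the circle, the list is written out in Corollary \ref{cor.circle}.

\begin{corollary}\label{intro.typeI}
The group $\Diff^1_0(M)$ is of type I if $d=1$, or if $d\geq3$ and $\pi_1(M)$ is finite. It is not of type I if $d=2$.
\end{corollary}

In Section \ref{sec.T} we draw a second consequence.

\begin{theorem}\label{intro.T}
The group $\Diff^1_0(M)$ has property (T), with a finite Kazhdan set.
\end{theorem}

This includes the circle. By contrast, for $M=S^1$ and $r>3/2$, the Liouville cocycle used by Navas \cite{Navas} prevents $G^r$ from having property (T).

\medskip

Our strategy comes from the work of Barritault, Jahel and Joseph \cite{BJJ} on isometry groups of Urysohn spaces. For a permutation group, let $p_A$ be the projection onto the vectors fixed by the pointwise stabilizer of a finite set $A$. They call a representation \defin{dissociated} if $p_Ap_B=p_{A\cap B}$. They establish this identity along an increasing sequence of subgroups, pass to the limit by the reverse martingale theorem, and deduce that all representations are sums of induced ones. The relation with systems of imprimitivity is pointed out in their later paper \cite{BJJ2}.

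Here the identity has to be stated for all \emph{closed} sets $A,B\subseteq M$, and we prove it in Section \ref{sec.dissociation}. It attaches to each representation a projection-valued measure on the space of closed subsets of $M$, which we call its \defin{support measure}. Realizations of representations over spaces of closed sets go back to Ismagilov \cite{Is1,Is2}. This step is close to his work, and we claim no priority for it.

In \cite{BJJ} the pointwise stabilizers are open, so continuity alone provides enough fixed vectors. The group $G$ is connected, and a priori the support measure could be concentrated on the single closed set $M$. The main work is to rule this out.

\begin{theorem}[see Section \ref{sec.size}]\label{intro.size}
Let $1\leq r<1+d/2$. The support measure of every continuous unitary representation of $G^r$ is concentrated on sets of finite $2(r-1)$-dimensional Hausdorff measure. For $r=1$, it is concentrated on finite sets.
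\end{theorem}

We first show, by a variant of the Alaoglu--Birkhoff argument, that vectors with a H\"older orbit map are dense. Among many disjointly supported diffeomorphisms of controlled size, most barely move such a vector. We can therefore shrink a typical cube through all dyadic scales at a summable cost. As in Mautner's lemma, the vector is then almost fixed by \emph{every} diffeomorphism isotopic to the identity inside that cube.

\paragraph{Consequences for quasi-invariant measures.}
Applied to Koopman representations, these estimates give the following.

\begin{theorem}\label{intro.measures}
Let $1\leq r<1+d/2$.
\begin{enumerate}
\item If the law of a random closed set $X\subseteq M$ is quasi-invariant under $G^r$, then $\partial X$ almost surely has finite $2(r-1)$-dimensional Hausdorff measure. In particular, if $r=1$ and $d\geq2$, then $X$ is almost surely finite or equal to $M$.
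\item No Borel probability measure on $\Homeo(M)$ is quasi-invariant under left translation by $G^r$.
\end{enumerate}
\end{theorem}

Shavgulidze's measures \cite{Shavgulidze} show that the second item fails for large $r$.

\section{Background on representations and diffeomorphisms}

Representations are unitary and strongly continuous. Our groups are separable, so every representation is a direct sum of separable ones, and we only consider separable Hilbert spaces. The projection onto the vectors fixed by a subgroup $K$ is denoted by $p_K$. These projections are respected by intertwining operators, and commuting subgroups have commuting projections. We use two further classical facts, both recalled in \cite[Sec.~2]{BJJ}.

\begin{lemma}\label{lem.classical}
Let $\pi$ be a unitary representation of a group $K$.
\begin{enumerate}
\item (Reverse martingale theorem.) If $K$ is the increasing union of subgroups $K_k$, then $p_{K_k}\to p_K$ strongly.
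\item (Alaoglu--Birkhoff.) The vector $p_K\xi$ lies in the closed convex hull of $\pi(K)\xi$. Hence $\|\xi-p_K\xi\|\leq\sup_{g\in K}\|\pi(g)\xi-\xi\|$.
\end{enumerate}
\end{lemma}

We need Mackey's imprimitivity theorem \cite[Ch.~6]{Folland} in the following case.

\begin{theorem}[Mackey]\label{thm.Mackey}
Let $\Lambda$ be a connected Lie group acting linearly on $\R^m$. Let $\pi_0$ be a representation of $\R^m\rtimes\Lambda$, and let $E$ be a projection-valued measure on $\R^m$ with $\pi_0(a)E(\Omega)\pi_0(a)\inv=E(a\Omega)$. Then there are a representation $\tau$ of $\Lambda$ on a space $\KK$ and an identification of the space of $\pi_0$ with $L^2(\R^m;\KK)$, under which $E(\Omega)$ is multiplication by $1_\Omega$ and
\[(\pi_0(v,l)f)(v+ly)=|\det l|^{-1/2}\,\tau(l)f(y).\]
\end{theorem}

A \defin{chart} is an open subset of $M$ identified with $\R^d$ by a smooth diffeomorphism. Isotopies are smooth and start at the identity. For $U\subseteq M$ open, $D(U)$ is the group of endpoints of isotopies supported in a compact subset of $U$. Thus $D(M)=D$, and $G_A$ is the closure of $D(M\setminus A)$ in $G$. We write $e^X$ for the time-one map of a smooth vector field $X$. The fragmentation lemma and Thurston's theorem that $D(U)$ is simple for connected $U$ \cite[Ch.~2]{Banyaga} give the following.

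\begin{lemma}\label{lem.fragmentation}
Let $U=\bigcup_iU_i$ be a union of open sets. Then $D(U)$ is generated by the maps $e^X$ with $X$ compactly supported in some $U_i$.
\end{lemma}

For $g\in D$ we may therefore set
\[\ell_r(g)=\inf\Big\{\sum_i\|X_i\|_{C^r}\colon g=e^{X_1}\cdots e^{X_k}\Big\}.\]
This function is subadditive. By the usual Gr\"onwall estimates for flows, $\ell_r(g)\to0$ implies $g\to\mathrm{id}$ in $G^r$.

Given a Riemannian metric, every $g$ in a small enough $C^1$ neighborhood of the identity is joined to the identity by the path of diffeomorphisms $g_t(x)=\exp_x(t\exp_x\inv g(x))$. For smooth $g$, we call this the \defin{geodesic isotopy} of $g$.

\begin{lemma}\label{lem.nomeasure}
A finite $D(U)$-invariant measure on $M$ vanishes on $U$.
\end{lemma}

\begin{proof}
A closed ball of a chart contained in $U$ has infinitely many pairwise disjoint images under $D(U)$, and countably many such balls cover $U$.
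\end{proof}

\section{Dissociation for diffeomorphism groups}\label{sec.dissociation}

In this section, $r\geq1$ is arbitrary and $\pi$ is a representation of $G^r$ on $\HH$. For $U$ open and $A$ closed, put $P(U)=p_{D(U)}$ and $p_A=P(M\setminus A)$. By Lemma \ref{lem.fragmentation},
\begin{equation}\label{eq.meet}
P\Big(\bigcup_iU_i\Big)=\bigwedge_iP(U_i).
\end{equation}

\subsection{Obtaining dissociation via exhaustions}

\begin{theorem}\label{thm.dissociation}
For all closed sets $A,B\subseteq M$, we have $p_Ap_B=p_{A\cap B}$.
\end{theorem}

\begin{proof}
By \eqref{eq.meet}, it suffices to show that the projections $P(U)$ commute. This is clear for disjoint open sets.

\begin{claim}
If $U,V$ are intersecting convex open subsets of a chart, then $P(V)P(U)=P(U\cup V)$.
\end{claim}

\begin{cproof}
Assume that $0\in U\cap V$. Write $U\cup V$ as an increasing union of open sets $W_k$ with compact closure in $U\cup V$. Then $D(U\cup V)$ is the increasing union of the groups $D(W_k)$.

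The convex hull of $\{0\}\cup(\overline{W_k}\setminus V)$ is a compact subset of $U$. Choose a non-negative $\chi\in C^\infty_c(U)$ equal to $1$ on it. The forward flow of the field $-\chi(x)x$ maps $V$ into itself, and it eventually maps $\overline{W_k}\setminus V$ into $V$. So there is $g_k\in D(U)$ with $g_k(W_k)\subseteq V$.

Let $\xi\in P(U)\HH$ and $\eta\in P(V)\HH$. The vector $\eta_k=\pi(g_k\inv)\eta$ is fixed by $D(W_k)$, whence
\[\langle\xi,\eta\rangle=\langle\xi,\eta_k\rangle=\langle P(W_k)\xi,\eta_k\rangle.\]
By Lemma \ref{lem.classical}, $P(W_k)\xi$ converges in norm to $P(U\cup V)\xi$. This limit is fixed by every $g_k$. Therefore $\langle\xi,\eta\rangle=\langle P(U\cup V)\xi,\eta\rangle$.
\end{cproof}

Every open subset of a chart is a union of convex open sets. By the claim and \eqref{eq.meet}, the projections of any two open subsets of one chart commute. Two open subsets of $M$ of small enough diameter are either disjoint or contained in a common chart, so their projections commute. Applying \eqref{eq.meet} once more finishes the proof.
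\end{proof}

\subsection{The support measure}

Let $\FF$ be the compact metrizable space of closed subsets of $M$, including $\emptyset$.

\begin{corollary}\label{cor.support}
There is a unique projection-valued measure $E$ on $\FF$ such that
\[P(U)=E(\{A\colon A\cap U=\emptyset\})\quad\text{for every open }U\subseteq M.\]
It satisfies $\pi(g)E(\Omega)\pi(g)\inv=E(g\Omega)$ for all $g\in G^r$. An operator that intertwines two representations also intertwines their measures.
\end{corollary}

\begin{proof}
Let $(U_k)$ be a countable base of $M$. The commuting projections $P(U_k)$ have a joint spectral measure on $\{0,1\}^{\mathbb N}$. Let $E$ be its image under
\[\omega\mapsto A(\omega)=M\setminus\bigcup\{U_k\colon\omega_k=1\}.\]
By \eqref{eq.meet}, almost every $\omega$ has two properties. First, if $U_i$ is covered by finitely many $U_k$ with $\omega_k=1$, then $\omega_i=1$. Second, if $\omega_i=1$ whenever $\overline{U_i}\subseteq U_j$, then $\omega_j=1$. For such $\omega$, compactness shows that $A(\omega)\cap U_j=\emptyset$ if and only if $\omega_j=1$. This proves the formula for basic open sets, and \eqref{eq.meet} extends it to all open sets.

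The sets $\{A\colon A\cap U=\emptyset\}$ are closed under finite intersections and generate the Borel $\sigma$-algebra. This gives uniqueness, the assertion on intertwiners, and equivariance under $D$. When tested against continuous functions on $\FF$, equivariance passes to the closure $G^r$.
\end{proof}

We call $E$ the \defin{support measure} of $\pi$, and we write $\mu_\eta(\Omega)=\|E(\Omega)\eta\|^2$.

\section{The size of the support}\label{sec.size}

Fix $r$ with $0\leq\alpha:=r-1<d/2$ and a representation $\pi$ of $G^r$ on $\HH$.

\subsection{H\"older vectors}

We say that $\eta\in\HH$ is a \defin{H\"older vector} with constant $K$ if
\[\|\pi(g)\eta-\eta\|^2\leq K\ell_r(g)\quad\text{for all }g\in D.\]

\begin{lemma}\label{lem.Holder}
H\"older vectors are dense in $\HH$.
\end{lemma}

\begin{proof}
Fix $\xi\in\HH$. For $t\geq0$, put
\[C_t=\bigcap_{t'>t}\overline{\mathrm{conv}}\{\pi(g)\xi\colon g\in D,\ \ell_r(g)\leq t'\},\qquad \varphi(t)=\min_{\eta\in C_t}\|\eta\|^2.\]
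The function $\varphi$ is non-increasing, and it is right-continuous by weak compactness. Hence it is lower semicontinuous. For $K>0$, the function $\varphi(t)+Kt/4$ therefore attains its minimum at some $t_K\leq4\|\xi\|^2/K$. Let $\eta_K$ be the vector of minimal norm in $C_{t_K}$.

For $g\in D$, subadditivity shows that $\frac12(\eta_K+\pi(g)\eta_K)\in C_{t_K+\ell_r(g)}$. Minimality and the parallelogram identity give
\[\|\eta_K\|^2\leq\|\eta_K\|^2-\tfrac14\|\pi(g)\eta_K-\eta_K\|^2+\tfrac14K\ell_r(g).\]
So $\eta_K$ is a H\"older vector with constant $K$. As $K\to\infty$ we have $t_K\to0$, and continuity of $\pi$ gives $\eta_K\to\xi$.
\end{proof}

For the next three statements, fix a H\"older vector $\eta$ with constant $K$ and $\|\eta\|\leq1$. Write $|g|=\|\pi(g)\eta-\eta\|$. This function is symmetric and subadditive. The symbol $\avg$ denotes a uniform average over a finite set.

\begin{lemma}\label{lem.average}
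Let $X_1,\dots,X_N$ be smooth vector fields with disjoint supports. Let $L\geq1$ be such that $\|\sum_{i\in I}X_i\|_{C^r}\leq L$ for every $I\subseteq\{1,\dots,N\}$. Then
\[\avg_i|e^{X_i}|\leq(2\sqrt K+4)\,(L^2/N)^{1/6}.\]
\end{lemma}

\begin{proof}
Let $n\geq1$. The unitaries $u_i=\pi(e^{X_i/n})$ commute. Put $\zeta_0=\eta$, $\zeta_i=\frac12(1+u_i)\zeta_{i-1}$ and $\zeta=\zeta_N$. The vector $\zeta$ is a convex combination of vectors $\pi(g)\eta$ with $\ell_r(g)\leq L/n$, so $\|\zeta-\eta\|\leq\sqrt{KL/n}$. Moreover, $\zeta$ is the image of $\zeta_{i-1}$ under a contraction that commutes with $u_i$. Thus
\[\sum_i\|(1-u_i)\zeta\|^2\leq\sum_i\|(1-u_i)\zeta_{i-1}\|^2=4\sum_i\big(\|\zeta_{i-1}\|^2-\|\zeta_i\|^2\big)\leq4.\]
Since $\pi(e^{X_i})=u_i^n$, the Cauchy--Schwarz inequality yields
\[\avg_i|e^{X_i}|\leq2\sqrt{KL/n}+2n/\sqrt N.\]
Take $n=\lceil(LN)^{1/3}\rceil$.
\end{proof}

\subsection{Shrinking cubes}

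Fix a chart, and let $Q=(0,1)^d$ and $Q'=(\frac14,\frac34)^d$. For $0<s\leq1$, an \defin{$s$-cube} is a set $q=x+sQ$ contained in $(-2,2)^d$. Its \defin{core} is $x+sQ'$. If $X$ is a smooth field compactly supported in $Q$, let $X^q$ be its rescaled copy in $q$, given by $X^q(x+sy)=sX(y)$. If $q$ ranges over disjoint $s$-cubes and the fields $X_q$ belong to a fixed finite set $\mathcal X$, then
\begin{equation}\label{eq.scaling}
\Big\|\sum_q(X_q)^q\Big\|_{C^r}\leq C_{\mathcal X}\,s^{-\alpha}.
\end{equation}
The constant $C_{\mathcal X}\geq1$ depends neither on $s$ nor on the number of cubes.

\begin{lemma}\label{lem.shrinking}
There is a constant $C$, depending only on $K$, $r$ and the chart, with the following property. Partition a family of disjoint $s$-cubes into possibly empty classes $\QQ_1,\dots,\QQ_m$, and let $W_j$ be the union of the cores of the cubes in $\QQ_j$. Then
\[\avg_j\|\eta-P(W_j)\eta\|\leq C\,(s^{2\alpha}m)^{-1/6}.\]
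\end{lemma}

\begin{proof}
For $b\in\{0,1\}^d$, let $f_b(y)=(y+b)/2$. This is the time-one map of the field $(\log2)(b-y)$. Up to time one, the trajectories starting in $\overline{Q'}$ stay in a compact subset of $Q$. After a cut-off, we obtain a field $Z_b$ compactly supported in $Q$ with $e^{Z_b}=f_b$ on $Q'$.

For a word $w=b_1\cdots b_k$ and a cube $q=x+sQ$, put $q_w=x+sf_{b_1}\cdots f_{b_k}(Q)$. Denote by $\mathcal W_k$ the set of the $2^{dk}$ words of length $k$. The cubes $q_w$, for $w\in\mathcal W_k$, are disjoint $2^{-k}s$-cubes. Let $c_{j,w,b}$ be the time-one map of $\sum_{q\in\QQ_j}(Z_b)^{q_w}$, and set
\[\lambda_j=2\sum_{k\geq0}\ \avg_{w\in\mathcal W_k,\ b}|c_{j,w,b}|.\]
For fixed $k$ and $b$, we have here $m2^{dk}$ disjointly supported fields, indexed by the pairs $(j,w)$. By \eqref{eq.scaling} and Lemma \ref{lem.average},
\[\avg_j\lambda_j\leq C'\sum_{k\geq0}\Big(\frac{s^{-2\alpha}2^{2\alpha k}}{m2^{dk}}\Big)^{1/6}=C\,(s^{2\alpha}m)^{-1/6}.\]
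The series converges because $2\alpha<d$. By Lemma \ref{lem.classical}, it remains to prove the following.

\begin{claim}
For every $g\in D(W_j)$, we have $|g|\leq\lambda_j$.
\end{claim}

For a word $w$, let $g^w$ be obtained by transporting $g|_q$ to $q_w$ by the homothety $q\to q_w$, for each $q\in\QQ_j$, and extending by the identity. The map $g\mapsto g^w$ is a homomorphism. Since $g^w$ is supported in the cores of the cubes $q_w$, we have
\[g^{wb}=c_{j,w,b}\,g^w\,c_{j,w,b}\inv,\qquad\text{so}\qquad|g^w|\leq|g^{wb}|+2|c_{j,w,b}|.\]
Averaging and iterating, we get $|g|\leq\lambda_j+\avg_{w\in\mathcal W_k}|g^w|$ for every $k$.

If $g=e^X$ with $X$ compactly supported in $W_j$, then \eqref{eq.scaling} and Lemma \ref{lem.average} show that the last average is $O(2^{-(d-2\alpha)k/6})$, with a constant depending on $X$ and $s$. By Lemma \ref{lem.fragmentation} and subadditivity, this average tends to $0$ for every $g\in D(W_j)$. This proves the claim and the lemma.
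\end{proof}

Fix a Riemannian metric. Let $\NN(A,s)$ be the least number of open balls of radius $s$ needed to cover $A$.

\begin{proposition}\label{prop.tail}
There is a constant $C$ such that, for all $0<s\leq1$ and $t>0$,
\[\mu_\eta\big(\{A\colon\NN(A,s)>ts^{-2\alpha}\}\big)\leq Ct^{-1/6}.\]
\end{proposition}

\begin{proof}
Consider a family of disjoint $s$-cubes in a chart, and let $n(A)$ be the number of their cores that meet $A$. Assign the cubes to $m$ classes independently and uniformly at random. If $n(A)\geq m$, then $A$ meets a given $W_j$ with probability at least $1-(1-1/m)^m\geq\frac12$. Hence there is a partition for which
\[\tfrac12\,\mu_\eta(n(A)\geq m)\leq\avg_j\mu_\eta(A\cap W_j\neq\emptyset)=\avg_j\|\eta-P(W_j)\eta\|^2.\]
As $\|\eta\|\leq1$, Lemma \ref{lem.shrinking} gives
\begin{equation}\label{eq.count}
\mu_\eta(n(A)\geq m)\leq2C(s^{2\alpha}m)^{-1/6}.
\end{equation}

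Now fix finitely many charts whose subsets $[-1,1]^d$ cover $M$. Choose $c\geq1$ such that all $(s/c)$-cubes in these charts have diameter less than $s$, for every $s\leq1$. In each chart, $[-1,1]^d$ is covered by the cores of $3^d$ families of disjoint $(s/c)$-cubes, taken from shifted grids. This gives $\kappa$ families in all, with $\kappa$ independent of $s$. If $\NN(A,s)>ts^{-2\alpha}$, then $n(A)\geq\lceil ts^{-2\alpha}/\kappa\rceil$ for one of them. Apply \eqref{eq.count}, with $s/c$ in place of $s$, to each family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro.size}]
Let $\Omega$ be the set of all $A\in\FF$ with $\liminf_k2^{-2\alpha k}\NN(A,2^{-k})=\infty$. By Proposition \ref{prop.tail} and Fatou's lemma, $\mu_\eta(\Omega)=0$ for every H\"older vector $\eta$. By Lemma \ref{lem.Holder}, $E(\Omega)=0$. Every set outside $\Omega$ has finite $2\alpha$-dimensional Hausdorff measure, and is finite if $\alpha=0$.
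\end{proof}

\section{Representations of $\Diff^1_0(M)$}

From now on $r=1$, until Section \ref{sec.measures}.

\subsection{Some properties of stabilizers}

Let $Y_n\subseteq\FF$ be the manifold of $n$-point subsets of $M$, where $n\geq1$. The group $G$ acts transitively on it. Fix $A=\{x_1,\dots,x_n\}\in Y_n$ and disjoint charts $U_i$ centered at the points $x_i$. The sets in $Y_n$ with one point in each $U_i$ form an open set $O=\R^{nd}$, in which $A$ is the origin. Put $U=\bigcup_iU_i$. Let $U^\rho$ be the union of the $n$ cubes $(-\rho,\rho)^d\subseteq U_i$, and let $O^\rho=(-\rho,\rho)^{nd}$.

We use a Riemannian metric that is Euclidean on $U^3$. It gives a volume on $Y_n$, and $J(g,y)>0$ denotes the Jacobian of $g\in G$ at $y\in Y_n$.

Choose $\chi\in C_c^\infty(U)$ equal to $1$ on $U^3$. For $v=(v_i)\in\R^{nd}$, let $t_v$ be the time-one map of the field equal to $\chi v_i$ on $U_i$. For small $v$, it acts on $O^2$ as the translation by $v$. So $(v,h)\mapsto t_vh$, for $v$ small and $h\in\St A$, is a homeomorphism onto an open subset of $G$.

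Finally, let $S_A=\{g\in G\colon g(x_i)=x_i\text{ and }d_{x_i}g=\mathrm{id}\text{ for all }i\}$.

\begin{lemma}\label{lem.stabilizers}
The group $G_A$ is open in $S_A$ and is its identity component. The quotient $L_A$ is a Lie group, and taking differentials at $A$ defines a local isomorphism $L_A\to\GL_d(\R)^n\rtimes\mathrm{Sym}(n)$ with kernel $S_A/G_A$. The group $\pi_0(L_A)$ is a quotient of the braid group $\pi_1(Y_n)$.
\end{lemma}

\begin{proof}
The group $G_A$ is connected and contained in $S_A$. Let $g\in S_A$ be close to the identity. Near each $x_i$, replace $g$ by $x+(1-\chi(x/s))(g(x)-x)$. These maps converge to $g$ in the $C^1$ topology as $s\to0$. After smoothing them, we see that $g$ is a limit of smooth diffeomorphisms equal to the identity near $A$. Their geodesic isotopies are supported away from $A$, so $g\in G_A$. This proves the first assertion. In particular, $G_A$ is normal in $\St A$.

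The differential $\St A\to\GL_d(\R)^n\rtimes\mathrm{Sym}(n)$ has kernel $S_A$. Cutting off linear maps gives a continuous local section, and the second assertion follows. The last one comes from the homotopy sequence of the bundle $\St A\to G\to Y_n$.
\end{proof}

Let $\sigma$ be a representation of $L_A$ on $\KK$, viewed as a representation of $\St A$. The representation $\Ind(\sigma)=\Ind_{\St A}^G(\sigma)$ acts on the Borel maps $F\colon G\to\KK$ that satisfy $F(xh)=\sigma(h)\inv F(x)$ for $h\in\St A$ and $\int_{Y_n}\|F\|^2<\infty$. The action is
\[(g\cdot F)(x)=J(g\inv,xA)^{1/2}F(g\inv x).\]
It is continuous, as one checks on continuous maps with compact support in $Y_n$. Up to isomorphism, it does not depend on the metric. For $A=\emptyset$, the group $L_A$ is trivial and $G$ acts trivially on $\Ind(\sigma)$.

\subsection{Finite supports and induced representations}

\begin{lemma}\label{lem.induced}
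Let $\sigma,\sigma'$ be representations of $L_A$.
\begin{enumerate}
\item The support measure of $\Ind(\sigma)$ assigns to $\Omega$ the multiplication by $1_{\Omega\cap Y_n}$.
\item The intertwiners $\Ind(\sigma)\to\Ind(\sigma')$ are exactly the maps $F\mapsto u\circ F$, where $u$ intertwines $\sigma$ and $\sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $V\subseteq M$ be open. If $x\in G$ and $xA\cap V=\emptyset$, then $x\inv D(V)x$ is a connected subgroup of $S_A$, so it lies in $G_A$. Thus $D(V)$ fixes every $F$ carried by $\{y\colon y\cap V=\emptyset\}$. Conversely, let $F$ be fixed by $D(V)$. Then $B\mapsto\int_{Y_n}|y\cap B|\,\|F\|^2(y)\,dy$ is a finite $D(V)$-invariant measure on $M$. By Lemma \ref{lem.nomeasure}, $F$ is carried by $\{y\colon y\cap V=\emptyset\}$. We conclude by the uniqueness in Corollary \ref{cor.support}.

2. The maps $F\mapsto u\circ F$ are clearly intertwiners. Let $T$ be any intertwiner. By Item 1 and Corollary \ref{cor.support}, it commutes with multiplication operators. So $(TF)(t_y)=u(y)F(t_y)$ for almost every $y$ near $0$, where $u$ is a bounded measurable field of operators. For each $g\in G$, equivariance gives
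\[u(gy)\,\sigma(t_{gy}\inv gt_y)=\sigma'(t_{gy}\inv gt_y)\,u(y)\]
for almost every $y$ such that $y$ and $gy$ are near $0$.

For small $v$ and $y$, the element $t_{y+v}\inv t_vt_y$ of $S_A$ is close to the identity, so it lies in $G_A$. Taking $g=t_v$, we find that $u$ is almost everywhere equal to a constant $u_0$ near $0$. Taking $g\in\St A$ and letting $y\to0$, we find that $u_0$ intertwines $\sigma$ and $\sigma'$. The intertwiner $F\mapsto TF-u_0\circ F$ vanishes on the maps carried by a neighborhood of $A$. By transitivity, it is zero.
\end{proof}

Since $G$ is not locally compact, Mackey's theorem does not directly give a converse to Item 1. We apply it to affine maps, and then use the $C^1$ topology to approximate diffeomorphisms by maps that are affine near most points. Related cocycles over configuration spaces were studied by Shimomura \cite{Shimomura}.

\begin{proposition}\label{prop.imprimitivity}
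Let $\pi$ be a representation of $G$ on $\HH$ whose support measure is concentrated on $Y_n$. Then $\pi\simeq\Ind(\sigma)$ for some representation $\sigma$ of $L_A$.
\end{proposition}

\begin{proof}
We begin with an observation.
\begin{itemize}
\item[$(*)$] If two isotopies $(g_t)$ and $(k_t)$ agree on an open set $W$ for all $t$, then $\pi(g_1)=\pi(k_1)$ on $E(\{y\colon y\subseteq W\})\HH$.
\end{itemize}
Indeed, for every compact $C\subseteq W$, the element $k_1\inv g_1$ lies in $D(M\setminus C)$. It therefore fixes each vector of $E(\{y\colon y\subseteq C\})\HH$.

\medskip\noindent\emph{Step 1: affine maps.}
Let $\Lambda$ be the universal cover of $\GL_d^+(\R)^n$. An element $a\in\R^{nd}\rtimes\Lambda$ is represented by a smooth path $(a_t)$ of maps of $U$ that start at the identity and are affine on each $U_i$. Let $W$ be open and relatively compact in $U$. Cutting off the time-dependent field that generates $(a_t)$, we obtain an isotopy $(g_t)$ of $M$ that agrees with $(a_t)$ on $W$. Set
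\[\pi_0(a)=\pi(g_1)\quad\text{on }E(\{y\in O\colon y\subseteq W\})\HH.\]
By $(*)$, this does not depend on the isotopy and is compatible with enlarging $W$.

It does not depend on the path either. Given a smooth homotopy $(a_{u,t})$ with fixed endpoints, a single cut-off function produces a smooth family $(g_{u,t})$. Then $u\mapsto g_{0,1}\inv g_{u,1}$ is an isotopy equal to the identity on $W$, and $(*)$ applies.

So $\pi_0(a)$ extends to an isometry of $E(O)\HH$. Composing isotopies shows that $\pi_0$ is a homomorphism. It is continuous, because for fixed $W$ we can arrange that $g_1\to\mathrm{id}$ as $a\to1$. It is also covariant for the restriction of $E$ to $O$.

Theorem \ref{thm.Mackey} now provides an identification $E(O)\HH=L^2(O;\KK)$ and a representation $\tau$ of $\Lambda$. For $\xi\in\HH$, we write $y\mapsto\xi(y)$ for the function that represents $E(O)\xi$. By equivariance of $E$, each $g\in G$ has a measurable field of unitaries $c(g,\cdot)$ such that
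\[(\pi(g)\xi)(gy)=J(g,y)^{-1/2}\,c(g,y)\,\xi(y)\quad\text{for almost every }y\in O^2\cap g\inv O^2.\]
For all $g,k\in G$, we have $c(gk,y)=c(g,ky)c(k,y)$ for almost every $y$ at which the right-hand side is defined.

\medskip\noindent\emph{Step 2: elements close to the identity.}
Choose an open neighborhood $\VV$ of the identity in $G$ so small that, for $g\in\VV$, the geodesic path $(g_t)$ is defined and equals $(1-t)x+tg(x)$ on $U^1$. We also require that $g(U^1)\subseteq U^2$ and that $\|dg-\mathrm{id}\|<\frac12$ on $U^1$. For $y\in O^1$, we regard the $n$-tuple $d_yg$ of differentials as an element of $\Lambda$, by lifting the segment that joins it to the identity.

\begin{claim}
For $g\in\VV$, we have $c(g,y)=\tau(d_yg)$ for almost every $y\in O^1$.
\end{claim}

\begin{cproof}
For $f\in L^2(O^1;\KK)$, define $(T(g)f)(gy)=J(g,y)^{-1/2}\tau(d_yg)f(y)$. The isometries $T(g)$ depend strongly continuously on $g\in\VV$. We must show that $\pi(g)f=T(g)f$, and by density we may assume that $g$ is smooth.

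Tile $U^1$ by small cubes $q$. Let $a_q$ be the first-order Taylor polynomial of $g$ at the center of $q$. Let $\psi_q$ be the rescaled copy in $q$ of a fixed function $\psi\in C_c^\infty((0,1)^d)$. As the mesh tends to $0$, the map $g+\sum_q\psi_q(a_q-g)$ tends to $g$ in the $C^1$ topology. We can take $\psi=1$ on a subcube of volume arbitrarily close to $1$. So there are smooth maps $g_k\in\VV$ with $g_k\to g$, and open sets $\Omega_k\subseteq O^1$ with $\mathrm{vol}(O^1\setminus\Omega_k)\to0$, such that $g_k$ is affine near each point of each $y\in\Omega_k$.

Near such a $y$, the geodesic isotopy of $g_k$ is a segment of affine maps. By Step 1, $\pi(g_k)$ and $T(g_k)$ therefore agree on $L^2(\Omega_k;\KK)$. Thus
\[\|\pi(g_k)f-T(g_k)f\|\leq2\|1_{O^1\setminus\Omega_k}f\|\to0.\qedhere\]
\end{cproof}

\noindent\emph{Step 3: the representation $\sigma$.}
Let $h\in\St A$. Apply the cocycle identity to $ht_v=(ht_vh\inv)h$. By the claim, there is $\delta>0$ such that, for every $v$ with $|v|<\delta$,
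\[c(h,y+v)=\tau\big(d_{hy}(ht_vh\inv)\big)\,c(h,y)\quad\text{for almost every $y$ with }|y|<\delta.\]
By Fubini's theorem, there is one $y$ with $|y|<\delta/2$ for which this holds for almost every $v$. The right-hand side is strongly continuous in $v$. So $c(h,\cdot)$ has a strongly continuous unitary version near $0$, and we let $\sigma(h)$ be its value at $0$.

The cocycle identity shows that $\sigma$ is a homomorphism. It is continuous, since $\sigma(h)=\tau(d_0h)$ for $h\in\VV\cap\St A$. By $(*)$, it is trivial on $D(M\setminus A)$, and hence on $G_A$. So $\sigma$ is a representation of $L_A$.

\medskip\noindent\emph{Step 4: the isomorphism.}
Let $\HH^0$ be the $G$-invariant subspace of vectors $\xi$ such that, for every $g\in G$, the function $(\pi(g)\xi)(\cdot)$ has a continuous version near $0$. For $\xi\in\HH^0$ and $x\in G$, put
\[\Theta\xi(x)=J(x,A)^{-1/2}\,(\pi(x\inv)\xi)(0).\]
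The chain rule for $J$ gives $\Theta(\pi(g)\xi)=g\cdot\Theta\xi$. Write $\zeta=\pi(x\inv)\xi$. For $h\in\St A$ and small $v$, Steps 2 and 3 give
\[\Theta\xi(xt_vh)=J(x,v)^{-1/2}\,\sigma(h)\inv\zeta(v).\]
So $\Theta\xi$ is continuous and transforms correctly under $\St A$. Moreover, for every Borel set $\Omega$ in a small neighborhood of $0$,
\[\int_{x\Omega}\|\Theta\xi\|^2=\int_\Omega\|\zeta(v)\|^2\,dv=\mu_\xi(x\Omega).\]
The measures $\|\Theta\xi\|^2\mathrm{vol}$ and $\mu_\xi$ thus agree near every point of $Y_n$. Hence $\Theta$ is an equivariant isometry from $\HH^0$ into $\Ind(\sigma)$.

Finally, fix a small open neighborhood $O'$ of $0$, and let $\xi\in C_c(O';\KK)\subseteq\HH$. Let $g\in G$. If $g\inv A$ is outside the support of $\xi$, then $\pi(g)\xi$ vanishes near $0$. Otherwise $g=ht_v\inv$ with $v\in O'$ and $h\in\St A$, and $\pi(g)\xi$ is continuous near $0$ by Steps 2 and 3. Therefore $\xi\in\HH^0$. The map $\Theta\xi$ is carried by $O'$, and $\Theta\xi(t_v)=\xi(v)$ for $v\in O'$. Since countably many translates of $O'$ cover $Y_n$, both the domain and the range of $\Theta$ are dense.
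\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm.classification}
Let $G=\Diff^1_0(M)$.
\begin{enumerate}
\item Every representation of $G$ is isomorphic to $\bigoplus_{n\geq0}\Ind(\sigma_n)$, where $\sigma_n$ is a representation of $L_{A_n}$.
\item The intertwiners from $\bigoplus_n\Ind(\sigma_n)$ to $\bigoplus_n\Ind(\sigma'_n)$ are given by the bounded sequences of intertwiners $\sigma_n\to\sigma_n'$.
\item The representations $\sigma_n$ in Item 1 are unique up to isomorphism. The sum is irreducible if and only if one $\sigma_n$ is irreducible and the others are zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $Y_0=\{\emptyset\}$. By Theorem \ref{intro.size}, $\HH=\bigoplus_{n\geq0}E(Y_n)\HH$, and each summand is $G$-invariant. Since $E(Y_0)=P(M)$ and $D$ is dense in $G$, the first summand is the space of invariant vectors. Proposition \ref{prop.imprimitivity} applies to the others, which proves Item 1. Intertwiners respect support measures, so Item 2 follows from Lemma \ref{lem.induced}. Item 3 follows from Item 2 and Schur's lemma.
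\end{proof}

We now specialize to $M=S^1$. Let $C_n\subseteq(S^1)^n$ be the set of $n$-tuples of distinct points in positive cyclic order. For $s\in\R^n$, define a representation $\pi_s$ on $L^2(C_n)$ by
\[(\pi_s(g\inv)f)(x_1,\dots,x_n)=\prod_{j=1}^ng'(x_j)^{\frac12+is_j}\,f(gx_1,\dots,gx_n).\]
Let $Z_s\leq\Z/n\Z$ be the group of cyclic shifts that fix $s$. It acts on $L^2(C_n)$ and commutes with $\pi_s$. For a character $\theta$ of $Z_s$, let $\pi_{s,\theta}$ be the restriction of $\pi_s$ to the $\theta$-eigenspace.

\begin{corollary}\label{cor.circle}
The non-trivial irreducible representations of $\Diff^1_+(S^1)$ are the $\pi_{s,\theta}$, with $n\geq1$. Two of them, $\pi_{s,\theta}$ and $\pi_{s',\theta'}$, are isomorphic if and only if $s'$ is a cyclic shift of $s$ and $\theta'=\theta$.
\end{corollary}

\begin{proof}
Let $A$ be the set of $n$-th roots of unity. Linear interpolation on each complementary arc shows that $S_A$ is connected. So $L_A=\R^n\rtimes\Z/n\Z$, where $\R^n$ records the logarithms of the derivatives at $A$. The irreducible representations of this group are induced from the characters $(s,\theta)$ of the subgroups $\R^n\rtimes Z_s$, with exactly the stated equivalences \cite[Ch.~6]{Folland}. The quotient of $G$ by the pointwise stabilizer of $A$ is $C_n$, so induction in stages gives the representations $\pi_{s,\theta}$.
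\end{proof}

\begin{proof}[Proof of Corollary \ref{intro.typeI}]
By Theorem \ref{thm.classification}, the commutant of $\bigoplus_n\Ind(\sigma_n)$ is the product of the commutants of the $\sigma_n$. So $G$ is of type I if and only if every $L_A$ is. We use the following standard facts \cite{BdlH}. Abelian groups and connected reductive Lie groups are of type I, and so is a Lie group with an open subgroup of finite index and of type I. By Thoma's theorem, a discrete group of type I is virtually abelian.

If $d=1$, the group $L_A$ is virtually abelian.

Let $d\geq3$ and let $\pi_1(M)$ be finite. The space $G/S_A$ is a component of the manifold of $n$-tuples of frames at distinct points. This manifold is obtained from the $n$-th power of the frame bundle by removing submanifolds of codimension at least $3$, so $\pi_1(G/S_A)$ is finite. Its quotient $S_A/G_A$ is then finite. Hence the identity component of $L_A$ has finite index and is a finite cover of $\R^n\times\mathrm{SL}_d(\R)^n$.

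If $d=2$ and $n\geq4$, the image of $\St A$ in the mapping class group of $(M,A)$ is a discrete quotient of $L_A$. By the Birman exact sequence, it contains a non-abelian free group of point-pushing maps.
\end{proof}

\section{Property (T) for $\Diff^1_0(M)$}\label{sec.T}

A compact set $S\subseteq G$ is a \defin{Kazhdan set} if there is $\varepsilon>0$ such that
\[\max_{g\in S}\|\pi(g)\xi-\xi\|\geq\varepsilon\]
for every unit vector $\xi$ of every representation without non-zero invariant vectors. The group has \defin{property (T)} if such a set exists.

\begin{proof}[Proof of Theorem \ref{intro.T}]
Cover $M$ by sets $B_1,\dots,B_k$, each a closed ball in some chart. For each $j$, choose $g_{j,1},\dots,g_{j,2k}\in D$ that map $B_j$ to pairwise disjoint sets. Let $S$ be the set of all these elements.

Let $\pi$ have no non-zero invariant vector. Its support measure is concentrated on non-empty finite sets. For a Borel set $B\subseteq M$, put
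\[T_B=\int\frac{|A\cap B|}{|A|}\,dE(A).\]
Then $0\leq T_B\leq1$ and $T_{gB}=\pi(g)T_B\pi(g)\inv$. For a unit vector $\xi$, the probability measure $\nu(B)=\langle T_B\xi,\xi\rangle$ therefore satisfies
\[|\nu(gB)-\nu(B)|\leq2\|\pi(g)\xi-\xi\|.\]
There is $j$ with $\nu(B_j)\geq1/k$, and there is $i$ with $\nu(g_{j,i}B_j)\leq1/(2k)$. Hence $\|\pi(g_{j,i})\xi-\xi\|\geq1/(4k)$.
\end{proof}

\section{Quasi-invariant measures and higher regularity}\label{sec.measures}

A Borel action of $G^r$ with a quasi-invariant probability measure $\nu$ has a Koopman representation on $L^2(\nu)$. It is a Borel homomorphism between Polish groups, so it is continuous. If a subgroup fixes $f\in L^2(\nu)$, then it preserves the finite measure $|f|^2\nu$.

\begin{proof}[Proof of Theorem \ref{intro.measures}]
1. Let $\nu$ be the law of $X$, and let $E$ be the support measure of the Koopman representation. Let $E'(\Omega)$ be the multiplication by the indicator of $\{X\colon\partial X\in\Omega\}$.

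\begin{claim}
For every open set $U$, we have $P(U)\leq E'(\{A\colon A\cap U=\emptyset\})$.
\end{claim}

\begin{cproof}
Let $f$ be fixed by $D(U)$, and put $\nu_f=|f|^2\nu$. In a chart contained in $U$, take a closed ball $B$ and a point $x\in B$. Elements of $D(U)$ map $B$ onto a sequence of balls decreasing to $\{x\}$. So $\nu_f(X\cap B\neq\emptyset)=\nu_f(x\in X)$, and these two events agree $\nu_f$-almost everywhere. Let $B$ exhaust the chart and let $x$ range over its rational points. We find that $\nu_f$-almost every $X$ either misses the chart or contains it. In both cases $\partial X$ misses the chart, and countably many such charts cover $U$.
\end{cproof}

Let $\mathcal C=\{A\colon\NN(A,s)\leq k\}$. It is a countable union of sets $\{A\colon A\subseteq B\}$, where $B$ is a union of $k$ closed balls of rational radius less than $s$, with centers in a fixed countable dense set. By the claim,
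\begin{equation}\label{eq.comparison}
E(\mathcal C)\leq E'(\mathcal C).
\end{equation}
So Proposition \ref{prop.tail} also holds for the measure $\|E'(\cdot)\eta\|^2$, and the proof of Theorem \ref{intro.size} applies to $E'$. For the last assertion of Item 1, note that the complement of a finite set in $M$ is connected when $d\geq2$.

2. Suppose that $\nu$ is such a measure. Let $U$ be non-empty and open, and let $f\in L^2(\nu)$ be fixed by $D(U)$. For $x\in M$, the image of $|f|^2\nu$ under $\phi\mapsto\phi(x)$ is $D(U)$-invariant, so it vanishes on $U$ by Lemma \ref{lem.nomeasure}. But every homeomorphism sends some point of a given countable dense set into $U$. Hence $f=0$.

Thus $P(U)=0$ for every non-empty open set $U$, and $E$ is concentrated on the single closed set $M$. This contradicts Theorem \ref{intro.size}, since $2(r-1)<d$.
\end{proof}

\begin{remark}\label{rem.sharp}
Supports need not be finite when $r>1$. Here is a variant of Ismagilov's measures on convergent sequences \cite{Is1,Is2}. For a frame $e\colon\R^d\to T_xM$, consider the image of $|v|^{-d}dv$ under $\exp_x\circ\,e$, restricted to the vectors $v$ for which $|e(v)|$ is less than half the injectivity radius. Let $\lambda_e$ be the sum of this measure and the Riemannian volume.

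Let $g\in G^r$ and $\beta=\min(r-1,1)>0$. The density $\rho$ of $g_*\lambda_e$ with respect to $\lambda_{dg\circ e}$ is bounded above and below, and $\rho(y)=1+O(\mathrm{dist}(y,gx)^\beta)$. Hence $\int(\sqrt\rho-1)^2\,d\lambda_{dg\circ e}<\infty$. For equivalent intensities, this condition implies that the Poisson processes have equivalent laws \cite{Takahashi}.

Choose $e$ with a law in the Lebesgue class of the frame bundle, and let $X$ be the union of $\{x\}$ and a Poisson process of intensity $\lambda_e$. The law of $X$ is quasi-invariant under $G^r$, and $\partial X=X$ is almost surely infinite. The proof of \eqref{eq.comparison} did not use the upper bound on $r$. Letting $s\to0$ in that inequality, we see that the support measure of the Koopman representation vanishes on finite sets. By Lemma \ref{lem.induced}, this representation is disjoint from the restrictions to $G^r$ of all those in Theorem \ref{intro.main}.
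\end{remark}

\begin{thebibliography}{99}

\bibitem{Banyaga} A.~Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem{BJJ} R.~Barritault, C.~Jahel and M.~Joseph, \emph{Unitary representations of the isometry groups of Urysohn spaces}, arXiv preprint, October 2024.

\bibitem{BJJ2} R.~Barritault, C.~Jahel and M.~Joseph, \emph{On dissociated infinite permutation groups}, arXiv:2504.14057.

\bibitem{BdlH} B.~Bekka and P.~de la Harpe, \emph{Unitary representations of groups, duals, and characters}, Amer. Math. Soc., 2020.

\bibitem{Folland} G.~B.~Folland, \emph{A course in abstract harmonic analysis}, CRC Press, 1995.

\bibitem{GMS} G.~A.~Goldin, R.~Menikoff and D.~H.~Sharp, \emph{Representations of a local current algebra in nonsimply connected space and the Aharonov--Bohm effect}, J. Math. Phys. 22 (1981).

\bibitem{Is1} R.~S.~Ismagilov, \emph{Unitary representations of the group of diffeomorphisms of a circle}, Funct. Anal. Appl. 5 (1971).

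\bibitem{Is2} R.~S.~Ismagilov, \emph{On unitary representations of the group of diffeomorphisms of a compact manifold}, Math. USSR Izv. 6 (1972).

\bibitem{Kirillov} A.~A.~Kirillov, \emph{Unitary representations of the group of diffeomorphisms and of some of its subgroups}, preprint, 1974; Selecta Math. Soviet. 1 (1981).

\bibitem{Navas} A.~Navas, \emph{Actions de groupes de Kazhdan sur le cercle}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem{Neretin} Yu.~A.~Neretin, \emph{Categories of symmetries and infinite-dimensional groups}, Oxford University Press, 1996.

\bibitem{Shavgulidze} E.~T.~Shavgulidze, \emph{A measure that is quasi-invariant with respect to the action of a group of diffeomorphisms of a finite-dimensional manifold}, Dokl. Akad. Nauk SSSR 303 (1988).

\bibitem{Shimomura} H.~Shimomura, \emph{1-cocycles on the group of diffeomorphisms}, J. Math. Kyoto Univ. 38 (1998).

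\bibitem{Takahashi} Y.~Takahashi, \emph{Absolute continuity of Poisson random fields}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem{VGG} A.~M.~Vershik, I.~M.~Gelfand and M.~I.~Graev, \emph{Representations of the group of diffeomorphisms}, Russian Math. Surveys 30 (1975), no.~6.

\end{thebibliography}

\end{document}
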